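# Moduli of log mixed Hodge structures beyond fans

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato, Nakayama and Usui construct a moduli space of log mixed Hodge structures from a fan, or a weak fan, of nilpotent cones. We extend their theorem to *local fans*. We prove that every admissible variation of mixed Hodge structure, in any number of parameters, fits into a local fan after a log modification of a compactified base. We also prove that weak fans do not suffice: the period map of surfaces of degree $d\ge5$ in $\mathbb P^3$ has no completion by a weak fan.

## 1. Introduction

We use the notation $\Lambda,G,\mathfrak g,D,\check D,D_\sigma,D^\sharp_\sigma,\mathcal B(\log)$ of [KNU1]. Throughout, $\Gamma\subset G_{\mathbb Z}$ is neat, and LMH means log mixed Hodge structure with polarized graded quotients.

The cone $\sigma$ of a nilpotent orbit is always sharp, rational and admissible. We call a cone that occurs in a nilpotent orbit a *Hodge cone*. Rational subcones of Hodge cones are Hodge cones. We write $\sigma^\circ$ for the relative interior and $\gamma\sigma$ for $\mathrm{Ad}(\gamma)\sigma$.

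A *weak fan* is a set of rational nilpotent cones, closed under faces, in which $\sigma=\tau$ whenever $\sigma^\circ\cap\tau^\circ\ne\emptyset$ and some $F\in\check D$ generates a nilpotent orbit with both cones.

### Known results

Theorems A and B of [KNU1], which extend [KU], say that $\Gamma\backslash D_\Sigma$ is a Hausdorff log manifold and a fine moduli space of LMH when $\Sigma$ is a fan strongly compatible with $\Gamma$. This was extended to weak fans in [KNU2]. A valuative version without fans is in [KNU3], but its spaces are not log manifolds in general.

To apply these theorems to a period map, one needs a weak fan that accommodates its degenerations. Such a weak fan is known to exist in the Hermitian case [AMRT], over curves, and for abelian monodromy [KU]. Deng and Robles [DR] proved existence over surfaces, including the mixed case. Green, Griffiths and Robles [GGR, §1.3] list existence in dimension $\ge3$ as open.

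In any dimension, Deng and Tsimerman [DT] complete the Stein factorization of a pure period map. Their completion records nilpotent orbits up to finite data, and it does not come with an ambient moduli space.

### New results

Call $\sigma$ a *$\Gamma$-cone* if it is a Hodge cone generated by logarithms of elements of $\Gamma$. For such a cone put
$$\Gamma_\sigma=\Gamma\cap\exp\sigma_{\mathbb R},\qquad X_\sigma=\Gamma_\sigma\backslash D_\sigma .$$
Two nilpotent orbits, or two nilpotent $i$-orbits, $(\sigma,Z)$ and $(\tau,Z')$ **meet** if $\sigma^\circ\cap\tau^\circ\neq\emptyset$ and $Z\cap Z'\ne\emptyset$.

**Definition.** A **local fan** is a $\Gamma$-stable set $\mathcal U\supset D$ of nilpotent orbits whose cones are $\Gamma$-cones, such that:

- (L1) the image $U_\sigma$ of $\mathcal U\cap D_\sigma$ in $X_\sigma$ is open for every $\Gamma$-cone $\sigma$;
- (L2) distinct elements of $\mathcal U$ do not meet.

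For a strongly compatible weak fan $\Sigma$, the set $D_\Sigma$ is a local fan. In a general local fan, the cones used may depend on the Hodge filtration.

For $S\in\mathcal B(\log)$, let $\mathrm{LMH}_{\mathcal U}(S)$ be the set of isomorphism classes of LMH on $S$ with $\Gamma$-level structure that satisfy the following condition locally on $S$. For some $\sigma$, the level structure reduces to one of type $(\Lambda,\mathrm{face}(\sigma),\Gamma_\sigma)$, and the associated nilpotent orbits lie in $\mathcal U$.

**Theorem 1.** *For every local fan $\mathcal U$, the quotient $\Gamma\backslash\mathcal U$ is a Hausdorff log manifold containing $\Gamma\backslash D$ as a dense open subset. The maps $U_\sigma\to\Gamma\backslash\mathcal U$ are local isomorphisms, and $\Gamma\backslash\mathcal U$ represents $\mathrm{LMH}_{\mathcal U}$.*

The case $\mathcal U=D_\Sigma$ is the moduli theorem of [KNU1, KNU2]. The next two theorems show what the extra generality gives.

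**Theorem 2.** *Let $S$ be a compact complex manifold and $S^*$ the complement of a simple normal crossing divisor. Let $H$ be an admissible graded-polarized variation of mixed Hodge structure on $S^*$ with $\Gamma$-level structure. Then there are a log modification $S'\to S$ and a local fan $\mathcal U$ such that the period map extends to a morphism $S'\to\Gamma\backslash\mathcal U$ in $\mathcal B(\log)$.*

**Theorem 3.** *Let $d\ge5$, and let $\mathcal H_d$ be the space of smooth surfaces of degree $d$ in $\mathbb P^3$. Let $S^*\to\mathcal H_d$ be a dominant morphism from a smooth connected quasi-projective variety. Let $\Gamma$ be any neat group containing the monodromy of the primitive cohomology over $S^*$. Then there is no normal crossing compactification $S\supset S^*$ and strongly compatible weak fan $\Sigma$ for which the period map extends to a morphism $S\to\Gamma\backslash D_\Sigma$.*

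Thus the existence problem for weak fans has a negative answer, even after finite covers and blow-ups, while local fans always exist. We do not determine the smallest dimension in which weak fans fail.

## 2. Separation of nilpotent orbits

We use two results of Kato, Nakayama and Usui.

**(K1)** [KNU2, §§2.5–2.6]. Let $\Sigma$ be a weak fan strongly compatible with a neat group $\Gamma$. Then $\Gamma\backslash D_\Sigma$ is a Hausdorff log manifold representing LMH of type $(\Lambda,\Sigma,\Gamma)$. For $\sigma\in\Sigma$, the map $X_\sigma\to\Gamma\backslash D_\Sigma$ is a local isomorphism. The map $D^\sharp_\Sigma\to\Gamma\backslash D^\sharp_\Sigma$ is a local homeomorphism, and $\Gamma\backslash D^\sharp_\Sigma=(\Gamma\backslash D_\Sigma)^{\log}$ is proper over $\Gamma\backslash D_\Sigma$.

In particular, $X_\rho\to X_\sigma$ is a local isomorphism for each face $\rho$ of $\sigma$. So is $X_\sigma\to \mathrm{Stab}_\Gamma(\sigma)\backslash D_\sigma$.

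**(K2)** [KNU3, Theorem 2.3]. The space $D^\sharp_{\rm val}$ is Hausdorff, and $G_{\mathbb Z}$ acts properly on it.

We recall from [KNU2, KNU3] what we need about this space. For each $\sigma$ there are continuous maps $D_\sigma^\sharp\leftarrow D^\sharp_{\sigma,\rm val}\to D^\sharp_{\rm val}$ extending the identity of $D$, and the first is proper. A valuative point determines a downward directed family of cones and a nonempty set $Z_0\subset\check D$. Its image in $D_\sigma^\sharp$ is $(\rho,Z)$, where $\rho$ is the smallest face containing a member of the family, and $Z\supset Z_0$. Hence two $i$-orbits that come from the same point of $D^\sharp_{\rm val}$ meet.

**Lemma 2.1.**

(a) *Let $p_\lambda\to p$ in $D_\sigma^\sharp$ and $p'_\lambda\to p'$ in $D^\sharp_\tau$ be nets. Suppose $\gamma_\lambda p_\lambda$ meets $p'_\lambda$, with $\gamma_\lambda\in G_{\mathbb Z}$. Then $\gamma_\lambda$ equals a constant $\gamma$ on a subnet, and $\gamma p$ meets $p'$.*

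(b) *Let $p_\lambda\in D_\sigma$ and $p_\lambda'\in D_\tau$ have classes converging to $x\in X_\sigma$ and $x'\in X_\tau$. Suppose $\gamma_\lambda p_\lambda$ meets $p'_\lambda$, with $\gamma_\lambda\in\Gamma$. Then on a subnet all $\gamma_\lambda$ lie in one double coset $\Gamma_\tau\gamma\Gamma_\sigma$, and $\gamma p$ meets $p'$ for some representatives $p,p'$ of $x,x'$.*

*Proof.* (a) For $N\in\rho^\circ$ and $F\in Z$, the curve $\exp(itN)F$ tends to the $i$-orbit $(\rho,Z)$ as $t\to\infty$ [KNU1, 2.4.3]. So there is a curve in $D$ tending to $p_\lambda$ whose $\gamma_\lambda$-translate tends to $p'_\lambda$.

Passing to a subnet, we get $F_\lambda\in D$ with $F_\lambda\to p$ and $\gamma_\lambda F_\lambda\to p'$. By properness we may assume that these two nets converge to valuative points $\alpha,\alpha'$. By (K2), $\gamma_\lambda=\gamma$ on a subnet and $\gamma\alpha=\alpha'$. So $\gamma p$ meets $p'$.

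(b) Using a common filtration, lift $p_\lambda$ and $p'_\lambda$ to $i$-orbits that still meet after applying $\gamma_\lambda$. By (K1), a subnet of these lifts converges after translation by $\Gamma_\sigma$ and $\Gamma_\tau$. Now apply (a). ∎

## 3. Proof of Theorem 1

Give $Y=\Gamma\backslash\mathcal U$ the quotient topology from $\bigsqcup U_\sigma$. Two points of $X_\sigma$ and $X_\tau$ are $\Gamma$-equivalent exactly when they are related through a diagram
$$X_\sigma\leftarrow X_\rho\xrightarrow{\ \gamma\ }X_{\gamma\rho}\to X_\tau, \tag{1}$$
where $\rho$ and $\gamma\rho$ are faces of $\sigma$ and $\tau$. These maps are local isomorphisms. Hence saturations of open sets are open, and each $U_\sigma\to Y$ is open.

*Charts.* We show that $U_\sigma\to Y$ is locally injective. By (1), it suffices to do this at the class $x$ of an orbit $p=(\sigma,Z)$.

Suppose that $x_\lambda\ne x'_\lambda$ both tend to $x$ and are related by $\gamma_\lambda\in\Gamma$. By Lemma 2.1(b) and (L2), on a subnet $\gamma_\lambda\in\Gamma_\sigma\gamma\Gamma_\sigma$ with $\gamma p=p$. Then $\gamma_\lambda$ stabilizes $\sigma$. This contradicts the local injectivity of $X_\sigma\to\mathrm{Stab}_\Gamma(\sigma)\backslash D_\sigma$.

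So the $U_\sigma$ provide charts, with transition maps (1). This makes $Y$ a log manifold in which $\Gamma\backslash D$ is open and dense.

*Hausdorffness.* Suppose the images of $x\in U_\sigma$ and $x'\in U_\tau$ cannot be separated. Then there are $\Gamma$-equivalent nets tending to $x$ and $x'$. By Lemma 2.1(b) and (L2), the two images coincide.

*Moduli.* The group $\Gamma$ acts freely on $D$, so LMH with $\Gamma$-level structure have no nontrivial automorphisms. The universal families on the $U_\sigma$ therefore glue along (1). By (K1), the members of $\mathrm{LMH}_{\mathcal U}(S)$ are exactly the families that are locally pulled back from $Y$. It remains to show that two morphisms $f,g:S\to Y$ inducing the same family are equal.

Near $s\in S$, lift $f$ and $g$ to $X_\sigma$ and $X_\tau$, with values $(\sigma,Z)$ and $(\tau,Z')$ at $s$. After translating one lift by $\Gamma$, the two reduced level structures have a common representative at a point of $s^{\log}$.

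The interior of the local monodromy cone then lies in $\sigma^\circ\cap\tau^\circ$, and the specializations of the Hodge filtration lie in $Z\cap Z'$. By (L2), $\sigma=\tau$. The two $\Gamma_\sigma$-level structures agree on the connected set $s^{\log}$, hence over a neighbourhood of $s$. By (K1), the two lifts agree there. ∎

## 4. Subdividing Hodge cones

In the pure case, the next proposition is essentially a special case of [DR, Theorem 2.2]. We prove it in the mixed case.

**Proposition 4.1.** *Let $\sigma,\tau$ be Hodge cones. As $\gamma$ runs over the elements of $G_{\mathbb Z}$ with $\dim(\gamma\sigma\cap\tau)=\dim\sigma$, only finitely many maps $\mathrm{Ad}(\gamma)|_{\sigma_{\mathbb R}}$ occur.*

*Proof.* Replacing $\tau$ by each of its faces, we need only consider $\gamma$ with
$$\gamma\sigma_{\mathbb R}\subset\tau_{\mathbb R},\qquad\gamma\sigma^\circ\cap\tau^\circ\ne\emptyset. \tag{2}$$
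Translating $\sigma$, we may assume that $\gamma=1$ satisfies (2). Then every solution of (2) preserves the relative monodromy filtration $W^\tau$ of $\tau$.

Fix $F$ generating a nilpotent orbit with $\tau$. By [CKS, Ka], $(W^\tau,F)$ is a mixed Hodge structure, $W$ consists of substructures, and $\tau_{\mathbb R}$ consists of $(-1,-1)$-morphisms. Deligne's bigrading therefore identifies $H_{0,\mathbb C}$ with $\mathrm{gr}^{W^\tau}H_{0,\mathbb C}$, compatibly with $W$, $F$ and $\tau_{\mathbb R}$.

We may thus replace $H_0$ by $H=\mathrm{gr}^{W^\tau}H_0=\bigoplus H_m$, with the induced data. Each $H_m$ is a pure Hodge structure, $(\tau,F)$ still generates a nilpotent orbit, and the elements $\gamma$ are now graded.

**Step 1: if $\gamma$ satisfies (2), then $(\gamma\sigma,F)$ generates a nilpotent orbit.** Admissibility and transversality are clear. For $N\in\gamma\sigma^\circ$, the Hodge–Riemann forms on the primitive parts of $\mathrm{gr}^WH$ are nondegenerate and vary continuously. They are positive on $\gamma\sigma^\circ\cap\tau^\circ$, hence on all of $\gamma\sigma^\circ$. The claim follows from the correspondence between polarized mixed Hodge structures and nilpotent orbits [CKS].

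Let $A\subset G$ be the $\mathbb Q$-group of automorphisms of the Hodge structure $H$ that lie in $G$. It fixes $F$. Let $\mathcal G$ be the set of graded $\gamma\in G_{\mathbb Z}$ such that $(\gamma\sigma,F)$ generates a nilpotent orbit. This set is stable under left multiplication by $A(\mathbb Z)$.

**Step 2: the maps $\mathrm{Ad}(\gamma)|_{\sigma_{\mathbb R}}$, for $\gamma\in\mathcal G$, form finitely many $A(\mathbb Z)$-orbits.** Fix a rational $N\in\sigma^\circ$ and put $N_\gamma=\mathrm{Ad}(\gamma)N$. Bars will denote induced maps on $\mathrm{gr}^W$.

Deligne attaches to $N_\gamma$ and the grading a canonical graded splitting $s(N_\gamma):\mathrm{gr}^WH\to H$ of $W$ (see [Sw]). It is rational, and it is equivariant under graded automorphisms preserving $W$. By equivariance it is a morphism of Hodge structures. Identify $H_{\mathbb Q}$ with $\mathrm{gr}^WH_{\mathbb Q}$ through $s(N)$. Then
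$$A=A_u\rtimes\bar A,\qquad \gamma=s(N_\gamma)\,\bar\gamma,\qquad s(N_\gamma)\in A_u(\mathbb Q).$$
Here $A_u$ is unipotent, and $\bar A$ is reductive because $\mathrm{gr}^WH$ is polarizable.

Let $\mathfrak a_j$ be the space of rational classes of type $(j,j)$ in $\bigoplus_k\mathrm{Lie\,Aut}(\mathrm{gr}^W_kH,\langle\,,\rangle_k)$. Thus $\mathfrak a_0=\mathrm{Lie}\,\bar A$. Let $Y\in\mathfrak a_0$ act by $m-k$ on $\mathrm{gr}^W_kH_m$, and consider the closed subvariety
$$\{(n,n^+)\in(\mathfrak a_{-1}\times\mathfrak a_1)_{\mathbb C}:\ [n^+,n]=Y\}.$$
For each of its points, $\mathfrak{sl}_2$-theory shows that $\mathrm{ad}\,n$ maps $\mathfrak a_{0,\mathbb C}$ onto $\mathfrak a_{-1,\mathbb C}$ and that $n$ determines $n^+$. So $n$ lies in the unique open orbit of $\bar A^\circ(\mathbb C)$, and the subvariety is a single closed orbit.

The pairs $(\bar N_\gamma,\bar N_\gamma^+)=\mathrm{Ad}(\bar\gamma)(\bar N,\bar N^+)$ are rational points of this orbit with bounded denominators. The lattice points in a closed orbit of a reductive group form finitely many orbits under an arithmetic subgroup [BHC, Theorem 6.9]. Also, $A_u(\mathbb Z)$ is cocompact in $A_u(\mathbb R)$. Modifying $\gamma$ by $A(\mathbb Z)$, we may therefore assume that $\bar N_\gamma$ lies in a finite set and that $s(N_\gamma)$ lies in a compact set.

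The Lefschetz decomposition for $\bar N_\gamma$ defines a polarization $B_\gamma$ of $\mathrm{gr}^WH$. This form is the $\bar\gamma$-translate of $B_1$, and it lies in a finite set.

For $X\in\sigma_{\mathbb R}$, the operator $X_\gamma=\bar\gamma X\bar\gamma^{-1}$ has type $(-1,-1)$, so it commutes with the Weil operator. Its adjoint for the Hodge metric is therefore its $B_\gamma$-adjoint $X_\gamma^\dagger$. Its squared Hodge norm is $\mathrm{tr}(X_\gamma X_\gamma^\dagger)=\mathrm{tr}(XX^\dagger)$, which is independent of $\gamma$.

Thus $\gamma X\gamma^{-1}$ is bounded. For integral $X$ it is also integral, so it takes finitely many values. This proves Step 2.

**Step 3.** Fix $\gamma_0\in\mathcal G$. Suppose $a\in A(\mathbb Z)$ and $a\gamma_0$ satisfies (2). Since $aF=F$, the $a$-translate of the $i$-orbit generated by $(\gamma_0\sigma,F)$ meets the one generated by $(\tau,F)$. By Lemma 2.1(a), there are only finitely many such $a$. Together with Steps 1 and 2, this proves the proposition. ∎

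**Proposition 4.2.** *Let $\sigma_1,\dots,\sigma_r$ be Hodge cones and let $T\subset G_{\mathbb Z}$ be finite. There is a finite rational fan $\Phi$ with support $\bigcup\sigma_i$, subdividing each $\sigma_i$, such that*
$$\gamma\in T,\quad\rho,\rho'\in\Phi,\quad\gamma\rho^\circ\cap\rho'^\circ\ne\emptyset\quad\Longrightarrow\quad\gamma\rho=\rho'.$$

*Proof.* Assume $1\in T=T^{-1}$. Let $\mathcal S$ be the semigroup of partially defined linear maps generated by the maps $\mathrm{Ad}(\gamma):\sigma_i\cap\gamma^{-1}\sigma_j\to\sigma_j$ with $\gamma\in T$. It is closed under inverses, and its domains are Hodge cones.

*The semigroup $\mathcal S$ is finite.* We use descending induction on the dimension $k$ of the domain. Let $w$ be a word with $k$-dimensional domain, and let $w_1$ be its shortest initial segment with $k$-dimensional domain. Then $w_1$ is a generator, or a generator composed with an element whose domain has larger dimension. So there are finitely many possibilities for $E=\mathrm{dom}\,w_1$.

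Each initial segment of $w$ from $w_1$ on is induced by some $\gamma\in G_{\mathbb Z}$ with $\dim(\gamma E\cap\sigma_j)=k$ for some $j$. By Proposition 4.1, the restrictions of these $\mathrm{Ad}(\gamma)$ to $E_{\mathbb R}$ lie in a finite set depending only on $E$. The domain of $w$ is cut out of $E$ by preimages of cones $\sigma_j$ under maps in this set, and $w$ is the restriction of one of these maps. So there are finitely many $w$.

*Cells.* Choose a finite set $\mathcal L$ of rational linear forms such that each domain is defined by inequalities $\ell\ge0$ with $\ell\in\mathcal L$. Put two points $x,y\in\bigcup\sigma_i$ in the same cell if:

- they lie in the same domains; and
- $\ell(\varphi x)$ and $\ell(\varphi y)$ have the same sign, for all $\ell\in\mathcal L$ and all $\varphi\in\mathcal S$ defined at $x$.

The identity of each $\sigma_i$ lies in $\mathcal S$, so the sign conditions already determine the domains. There are therefore finitely many cells, and they are relatively open rational polyhedral cones. The closure of a cell is obtained by weakening its strict inequalities, and it is a union of cells. Each $\varphi\in\mathcal S$ maps every cell in its domain onto a cell, because $\mathcal S$ is closed under composition and inverses.

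*The fan.* For a nonzero cell $P$, let $b_P\in P$ be the sum of the primitive integral generators of the rays of $\overline P$. Let $\Phi$ be the barycentric subdivision. Its cones are spanned by $b_{P_1},\dots,b_{P_n}$ for chains $\overline P_1\subsetneq\dots\subsetneq\overline P_n$.

If $\gamma\in T$ maps an interior point of such a cone $\rho$ into $\bigcup\sigma_i$, then a corresponding generator of $\mathcal S$ is defined on $\overline P_n$. It carries the chain to a chain and barycentres to barycentres. Hence $\gamma\rho\in\Phi$, which gives the assertion. ∎

## 5. Proof of Theorem 2

The idea of matching only those cones that meet along the given family is suggested by the monodromy complexes of [DT].

Since $\Gamma$ is neat, the local monodromy of $H$ is unipotent. So $H$ extends to an LMH on $S$ [KNU4, §12]. Choose finitely many coordinate polydiscs $P_a$, adapted to the boundary, and compact sets $K_a\subset P_a$ whose interiors cover $S$.

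A representative of the level structure on $P_a$ gives commuting monodromy logarithms. These define a linear map $\nu_a$ from an orthant onto a cone $C_a\subset\mathfrak g_{\mathbb R}$, which need not be sharp. The group $\Gamma_a=\Gamma\cap\exp (C_{a})_{\mathbb R}$ fixes $C_a$ pointwise.

**Local period maps.** Let $\Psi$ be a finite rational fan of sharp cones with support $C_a$ that subdivides the image of each face of the orthant. Its pullback under $\nu_a$ defines a log modification $P_a(\Psi)\to P_a$.

The monodromy cone at a point of $P_a(\Psi)$ has the form $\nu_a(\phi)\cap\rho$, with $\phi$ a face of the orthant and $\rho\in\Psi$. This is a convex union of faces of $\rho$, so it belongs to $\Psi$. Every cone of $\Psi$ occurs in this way, and is therefore a $\Gamma$-cone.

For a maximal $\sigma\in\Psi$ we have $\Gamma_\sigma=\Gamma_a$. By (K1), the open part of $P_a(\Psi)$ corresponding to $\sigma$ has a period map to $X_\sigma$.

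Call a nilpotent orbit an *$(a,\Psi)$-orbit* if it represents the image of a point lying over $K_a$. Since $P_a(\Psi)\to P_a$ is proper, the classes of these orbits form finitely many compact subsets of the spaces $X_\sigma$.

Say that $(\sigma,Z)$ *dominates* $(\rho,Z')$ if $\rho^\circ\subset\sigma^\circ$ and $Z'\subset Z$. If $\Psi'$ refines $\Psi$, then each $(a,\Psi')$-orbit is dominated by an $(a,\Psi)$-orbit.

**Matching the cones.** Fix one such fan $\Psi_a$ for each $a$. Consider the $\gamma\in\Gamma$ for which the translate of some $(a,\Psi_a)$-orbit meets some $(b,\Psi_b)$-orbit. By compactness and Lemma 2.1(b), they lie in finitely many double cosets $\Gamma_b\gamma\Gamma_a$.

Let $T$ be a finite set containing representatives of these double cosets for all $a,b$. Apply Proposition 4.2 to $T$ and all cones of all $\Psi_a$. This gives refinements $\Phi_a$ of $\Psi_a$ with the following property.

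> $(*)$ If $p$ is an $(a,\Phi_a)$-orbit, $p'$ is a $(b,\Phi_b)$-orbit, $\gamma\in\Gamma$, and $\gamma p$ meets $p'$, then $\gamma p=p'$.

Indeed, the dominating orbits also meet, so $\gamma\in\Gamma_bT\Gamma_a$. The groups $\Gamma_a$ and $\Gamma_b$ fix the respective cones. By Proposition 4.2, the cones of $\gamma p$ and $p'$ are equal. The orbits share a filtration, so they are equal too.

**Gluing.** Let $s$ lie in the interiors of $K_a$ and $K_b$. Near $s$, the two representatives of the level structure differ by some $\gamma\in\Gamma$. Take an arc through $s$ with any positive orders of contact with the boundary components through $s$.

Read in the two representatives, the nilpotent orbit of this arc is dominated by an $(a,\Phi_a)$-orbit and by a $(b,\Phi_b)$-orbit. By $(*)$, these two orbits correspond under $\gamma$. So the two subdivisions of the orthant at $s$ agree. The modifications $P_a(\Phi_a)$, restricted over the interiors of the $K_a$, therefore glue to a log modification $S'\to S$.

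**The local fan.** Let $L_j\subset X_{\sigma_j}$ be the finitely many compact sets formed by the classes of all $(a,\Phi_a)$-orbits. Call $(x,x')\in X_{\sigma_j}\times X_{\sigma_k}$ *bad* if there are representatives $p,p'$ and $\gamma\in\Gamma$ such that $\gamma p$ meets $p'$ but $\gamma p\ne p'$.

We claim that no net of bad pairs converges to a point of $L_j\times L_k$. Suppose one does, with witnesses $p_\lambda,p'_\lambda,\gamma_\lambda$. By Lemma 2.1(b), after passing to a subnet and changing representatives, $\gamma_\lambda$ equals a constant $\gamma$. By $(*)$, $\gamma p=p'$ for some representatives $p,p'$ of the limit.

By (K1), the cones of $p_\lambda$ and $p'_\lambda$ are eventually faces of the cones of $p$ and $p'$. So the cones of $\gamma p_\lambda$ and $p'_\lambda$ are faces of one cone and have a common interior point. They are equal, and hence $\gamma p_\lambda=p_\lambda'$. This contradiction proves the claim.

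By compactness there are open sets $O_j\supset L_j$ such that no $O_j\times O_k$ contains a bad pair. Let $\mathcal U$ consist of $D$ and all $\Gamma$-translates of representatives of points of the $O_j$.

Condition (L1) holds because saturations of open sets are open, by (1). Condition (L2) holds by the choice of the $O_j$, since a point of $D$ meets only itself. The pullback of $H$ to $S'$ lies in $\mathrm{LMH}_{\mathcal U}(S')$, so Theorem 1 gives the required morphism. ∎

## 6. An arithmetic obstruction to weak fans

Fix $d\ge5$. Let $V$ be the primitive lattice of a surface of degree $d$, with its intersection form. It is even, its discriminant group is cyclic, and its signature is $(2p,q)$ with $p\ge4$ and $q\ge44$. A point of $D$ is an isotropic $p$-dimensional subspace $F^2\subset V_{\mathbb C}$ on which $(v,\bar v)$ is positive.

Let $\Gamma_0$ be the monodromy group of $\mathcal H_d$. By Ebeling and Beauville [Be], it contains every isometry that acts trivially on $V^\vee/V$ and preserves the orientation of maximal positive subspaces.

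Write $U$ for the hyperbolic plane, $E_8$ for the *negative* definite root lattice, and $A_K=K^\vee/K$. Let $\ell(K)$ be the minimal number of generators of $A_K$. We use these results of Nikulin [Ni, 1.14.2, 1.13.5, 1.12.4] on an even indefinite lattice $K$.

- **(N1)** If $\operatorname{rk}K\ge\ell(K)+2$, then $K$ is determined by its signature and discriminant form, and $O(K)\to O(A_K)$ is onto.
- **(N2)** If $\operatorname{rk}K\ge\ell(K)+3$, then $K$ has an orthogonal summand $U$. If $\operatorname{rk}K\ge\ell(K)+9$ and its negative index is at least $8$, it has an orthogonal summand $E_8$.
- **(N3)** If $K$ has signature $(2,2)$, it embeds primitively in $U^2\oplus E_8$.

Let $J=\mathbb Za\oplus\mathbb Zb$, with $a^2=2$, $(a,b)=1$ and $b^2=-2$. Put
$$M=J\oplus E_8.$$
By Milgram's formula and (N1), this is the unique even lattice of signature $(1,9)$ with $|\det|=5$.

Fix a decomposition $V=U\oplus L$, with standard basis $e,f$ of $U$. Call a nondegenerate sublattice $P\subset L$ **good** if $L\to P^\vee$ is onto. Good sublattices are primitive. Nondegenerate primitive sublattices of good sublattices are good. Unimodular sublattices are good.

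**Lemma 6.1.** *Let $P$ be an even lattice of signature $(1,r)$ with $r\le9$. Any two good embeddings of $P$ in $L$ differ by an element of $\Gamma_0$ that fixes $e$ and $f$.*

*Proof.* Let $K$ be the orthogonal complement of a good embedding. The group $L/(P\oplus K)$ is the graph of an embedding $A_P(-1)\to A_K$. This gives a canonical isomorphism $A_K\cong A_P(-1)\oplus A_L$.

The lattice $K$ is indefinite, with $\operatorname{rk}K\ge40$ and $\ell(K)\le11$. By (N1), the two complements are isometric compatibly with these isomorphisms. Gluing gives an isometry of $L$ that is trivial on $A_L$ and carries one embedding to the other. If necessary, correct the orientation by the reflection in a vector of $K$ of square $2$, which exists by (N2). ∎

Identify $x\in L_{\mathbb R}$ with the element $N_x\in\mathfrak g_{\mathbb R}$ given by
$$N_x(v)=(v,e)x-(v,x)e.$$
Then $N_xf=x$ and $N_xN_y(v)=-(x,y)(v,e)e$. So these operators commute. The same formulas show that, for integral $x,y$, both the primitivity of $x$ and the number $|(x,y)|$ are invariant under simultaneous $G_{\mathbb Z}$-conjugacy.

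Call a nonzero cone in $L_{\mathbb R}$ *positive* if its interior consists of vectors of positive square.

**Lemma 6.2.** *Let $c,c'$ be positive cones of a weak fan that lie in a common subspace of $L_{\mathbb R}$ of signature $(1,r)$. If $c^\circ\cap c'^\circ\ne\emptyset$, then $c=c'$.*

*Proof.* The orthogonal complement of the subspace in $L_{\mathbb R}$ contains a positive definite subspace of dimension $2p-2$. Let $I$ be a maximal isotropic subspace of its complexification, and put $F^2=\mathbb Cf\oplus I$.

For $x$ in either cone, $N_x$ satisfies Griffiths transversality, and
$$\exp(iN_x)F^2=\mathbb C\big(f+ix+\tfrac12x^2e\big)\oplus I .$$
This lies in $D$ when $x^2>0$. So $F$ generates a nilpotent orbit with both cones. ∎

**Proposition 6.3.** *There is no weak fan $\Sigma$ with a subset $\Sigma_0$, contained in finitely many $G_{\mathbb Z}$-orbits, that satisfies the following.*

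> $(\dagger)$ *For every good $M'\subset L$ isometric to $M$, and every $x\in M'_{\mathbb Q}$ with $x^2>0$, there is a positive cone $c\in\Sigma_0$ with $x\in c^\circ$ and $c\subset M'_{\mathbb R}$.*

*Proof.* Suppose $\Sigma$ and $\Sigma_0$ exist. Let $\mathcal C\subset\Sigma$ be the set of faces of the cones occurring in $(\dagger)$. The inner products among the primitive ray generators of a cone of $\mathcal C$ are uniformly bounded. Let $\mu\ge0$ be the largest square of such a generator.

For a two-dimensional $\rho\in\mathcal C$, put $P_\rho=L\cap\rho_{\mathbb R}$ and $\Delta_\rho=|\det P_\rho|$. The cone $\rho$ is positive, and $P_\rho$ is good of signature $(1,1)$.

**Step 1: every primitive $n\in P_\rho\cap\rho^\circ$ satisfies $n^2\ge\frac52\Delta_\rho$.**

Suppose not, and complete $n$ to a basis $n,z$ of $P_\rho$. Extend the forms of $P_\rho$ and $J$ to an even form on the group $Q=P_\rho\oplus J$ by setting
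$$(n,a)=(n,b)=(z,a)=0,\qquad(z,b)=1.$$
The projection of $z$ to $J_{\mathbb R}$ is $\zeta=(a-2b)/5$, and $\zeta^2=-2/5$. The complement of $J_{\mathbb R}$ has basis $n,\ z-\zeta$, with Gram determinant $-\Delta_\rho+\frac25n^2<0$. So $Q$ has signature $(2,2)$.

By (N2) and (N3), $Q$ embeds primitively in an orthogonal summand $U^2\oplus E_8$ of $L$. The complement $M'$ of $J$ in this summand is good and isometric to $M$. The new embedding of $P_\rho$ is also good. By Lemma 6.1, we may move the whole configuration so that this embedding is the original one.

Now $n\in M'$ and $z\notin M'_{\mathbb R}$. The space $M'_{\mathbb R}+\rho_{\mathbb R}=M'_{\mathbb R}\oplus\mathbb R\zeta$ has signature $(1,10)$. By $(\dagger)$, $n$ is interior to a positive cone $c\subset M'_{\mathbb R}$ of $\Sigma$. Lemma 6.2 gives $\rho=c$, which contradicts $z\notin M'_{\mathbb R}$.

**Step 2: some two-dimensional $\rho\in\mathcal C$ has $\Delta_\rho\ge\frac52\mu$.**

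If $\mu=0$, then no ray of $\mathcal C$ is positive. The cones in $(\dagger)$ then have dimension at least two, and any two-dimensional face will do.

Suppose $\mu>0$, and let $u$ be a primitive generator of a ray of $\mathcal C$ with $u^2=\mu$. The hyperplane $M_0=\mathbb Za\oplus E_8$ of $M$ contains a copy of $U$, spanned by $a+r$ and $a+r'$ for roots $r,r'$ with $(r,r')=-1$. So $M_0$ contains a primitive vector of square $\mu$. Good copies of $M$ exist, since $J$ embeds primitively in $U^2$. By Lemma 6.1, there is a good copy of $M$ in $L$ with $u\in M_0$. We work in this copy.

For large $k$, choose $c_k$ as in $(\dagger)$ containing $x_k=u+b/k$. Write $x_k=\sum t_jv_j$, where $t_j\ge0$ and the $v_j$ are the primitive generators of $c_k$. Each $(v_j,u)$ is a positive integer, so $\sum t_j\le(x_k,u)$ is bounded. Hence the numbers $(v_i,x_k)$ are bounded.

Since $v_i^2\ge0$, $x_k\to u$ and $M$ has signature $(1,9)$, the $v_i$ lie in a finite set. So one cone $c$ occurs for infinitely many $k$. It contains $u$ and is not contained in $M_{0,\mathbb R}$.

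By Lemma 6.2, the face of $c$ with $u$ in its interior is $\mathbb R_{\ge0}u$. The two-dimensional faces through this ray span $c_{\mathbb R}$. So one of them, say $\rho$, is not contained in $M_{0,\mathbb R}$.

Let $u,z$ be a basis of $P_\rho$. The component of $z$ orthogonal to $M_0$ is a nonzero integer multiple of $b-a/2$, and $(b-a/2)^2=-5/2$. The complement of $u$ in $M$ is negative definite, so the component of $z$ orthogonal to $u$ has square at most $-5/2$. Hence $\Delta_\rho\ge\frac52\mu$.

**Step 3: the contradiction.**

Take $\rho$ from Step 2, with primitive generators $u,v$. Put $\Delta=\Delta_\rho$ and $k=[P_\rho:\mathbb Zu+\mathbb Zv]$. The lattice $P_\rho$ has a basis $u,n$ with $n=v/k+su$ and $0<s\le1$. This $n$ is primitive and lies in $\rho^\circ$.

From $(u,v)^2=u^2v^2+k^2\Delta$ we get
$$n^2\le2\mu+2\sqrt{\mu^2+\Delta}.$$
If $\mu=0$, this is at most $2\Delta$. If $\mu\ge2$, then $\mu\le\frac25\Delta$ and $\Delta\ge5$. So $\mu^2+\Delta\le\frac9{25}\Delta^2$, and again $n^2\le2\Delta$. Both cases contradict Step 1. ∎

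## 7. Proof of Theorem 3

A *marked arc* is a map from a punctured disc to $\mathcal H_d$, meromorphic at $0$ and with unipotent monodromy, together with a marking obtained by transport from a base point. It has a limit nilpotent orbit $(N,F)$.

On a normal crossing compactification of a level cover, $(N,F)$ depends only on the centre and the leading terms of the arc. So an arc can be moved into any dense Zariski open set without changing $(N,F)$.

**Proposition 7.1.** *There are a decomposition $V=U\oplus L$ and a good copy of $M$ in $L$ with the following property. For every rational $x$ in one component of $\{x\in M_{\mathbb R}:x^2>0\}$, there is a marked arc with $N\in\mathbb Q_{>0}N_x$ whose limit Hodge structure on $\mathrm{gr}_2=L_{\mathbb Q}$ has exactly $M_{\mathbb Q}$ as its space of Hodge classes.*

*Proof.* We use the K3-type periods of a triangle singularity, an idea that goes back to Pinkham, Brieskorn and Looijenga. Use homogeneous coordinates $x,y,z,w$, and let $o$ be the origin of the chart $w=1$. Give $x,y,z$ the weights $10,5,4$, and put
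$$g_0=x^2+y^4+z^5.$$

The following facts about this singularity, of type $W_{12}$, are standard (see [AGV]).

- Its geometric genus is $1$, and its Milnor lattice $T$ is even of signature $(2,10)$.
- The characteristic polynomial of its monodromy is the product of the 5th and 20th cyclotomic polynomials. So $|\det T|=5$, and the link is a rational homology sphere.
- The forms $y^iz^j\,dx\,dy\,dz/dg_0$, with $i\le2$ and $j\le3$, give a basis of $H^2(\{g_0=1\})$.

By (N2), $T\cong U\oplus M$.

Let $B$ be the affine space of polynomials $g_b=g_0+(\text{terms of weight}>20)$ of degree at most $d$. Let $X_b$ be the corresponding surface of degree $d$, and let $B^\circ$ be the open set where $X_b\setminus o$ is smooth.

For $b\in B^\circ$, a smoothing $X$ of $X_b$ gives an embedding $T\subset V$. It is primitive because $\det T$ is squarefree. Let $h$ be the hyperplane class. The space $V'=T^\perp\subset V_{\mathbb Q}$ is identified with the orthogonal complement of $h$ and the exceptional curves in the cohomology of a resolution of $X_b$. These spaces form a local system on $B^\circ$, since the family is equisingular at $o$.

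For a monomial $m$ of degree at most $d-4$, put $\omega_m=m\,dx\,dy\,dz/dg_b$. Since the geometric genus of the singularity is $1$, the forms with $m\ne1$ extend holomorphically to the resolution. They give $p-1$ independent classes in $V'_{\mathbb C}$.

**Step 1: $M$ is good.** Consider
$$(x^2+\alpha x^d)+(y^4+\beta y^{d-1})+(z^5+\gamma z^d)$$
with general coefficients, taking $\beta=\gamma=0$ if $d=5$. The nonzero critical values of the three summands scale independently, so $o$ is the only affine singular point. The surface is smooth at infinity, as one sees from $\partial_x,\partial_z,\partial_w$. So this polynomial defines a point $b_0\in B^\circ$.

The section of $X_{b_0}$ at infinity consists of lines that miss $o$. For $b$ near $b_0$, one of these lines gives a class $\lambda\in H_2(X,\mathbb Z)$ with $(\lambda,h)=1$ and $\lambda\perp T$.

By unimodularity, every element of $T^\vee$ is the restriction of some $v\in H_2(X,\mathbb Z)$. It is then also the restriction of $v-(v,h)\lambda\in V$. So $V\to T^\vee$ is onto. Writing $V=U\oplus L$ with $U\subset T$, we conclude that $M\subset L$ is good.

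**Step 2: for very general $b$, the space $V'$ has no nonzero Hodge classes.** The Hodge classes at very general points form a local subsystem $K\subset V'$ on $B^\circ$.

First, surfaces with a singular point other than $o$ on the plane $x=0$ have codimension at least two in $B$.

- For $d=5$ there are none. On that plane $\partial_wg_b=y^4$, and $X_b$ meets the line $x=y=0$ only at $o$.
- For $d\ge6$, the monomials $y^{d-1}\cdot\{x,y,z,w\}$ show that a singularity at a given point with $y\neq0$ imposes four conditions. The monomials $z^{d-1}\cdot\{x,y,z\}$ give three conditions at each point other than $o$ of the line $x=y=0$.

On the chart $x\ne0$, the multiples of $x^3$ generate all 2-jets and separate points. By the usual Lefschetz argument, a general point of any divisor in $B\setminus B^\circ$ therefore corresponds to a surface with exactly one further singularity, a node with $x\ne0$.

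The monodromy around such a divisor is the reflection in a vanishing cycle $\delta$. If it acted nontrivially on $K$, then $\delta$ would lie in $K$. But the period of $\omega_{x^{d-4}}$ over $\delta$ is not identically zero, because $x\neq0$ at the node. So all these reflections act trivially on $K$, and $K$ is constant.

By Deligne's global invariant cycle theorem, the restriction to $X_b\setminus o$ of a class in $K$ comes from the total space $\{(b,P):P\in X_b\setminus o\}$. This total space is an affine space bundle over the complement in $\mathbb P^3$ of $o$ (if $d\ge6$) or of the line $x=y=0$ (if $d=5$). Its rational $H^2$ is therefore $\mathbb Qh$. The space $V'\oplus\mathbb Qh$ injects into $H^2(X_b\setminus o,\mathbb Q)$, so $K=0$.

Fix a very general $b$ near $b_0$.

**Step 3: a limit in which the Hodge structure splits.** Let $m$ run over the eleven monomials $y^iz^j\ne y^2z^3$ with $i\le2$ and $j\le3$. For $a\in\mathbb C^{11}$, consider the surfaces
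$$g_b+\sum a_mt^{20-\mathrm{wt}(m)}m=0 .$$
Substituting $(t^{10}x,t^5y,t^4z)$ and dividing by $t^{20}$ gives $g_0+\sum a_mm+O(t)$. Suppose that $Y_a=\{g_0+\sum a_mm=0\}$ is smooth. Then our surface is smooth for small $t\ne0$, and the substitution identifies $H_2(Y_a)$ with $T$.

The monodromy around $t=0$ is trivial on both $T$ and $V'$. By Griffiths' extension theorem, the variation of Hodge structure extends across $t=0$ for $a$ in a dense Zariski open set.

Let $\eta_a\in T_{\mathbb C}$ be the class of the residue form on $Y_a$. At $Y_a=\{g_0=1\}$, homogeneity gives
$$\frac{\partial\eta_a}{\partial a_m}=-\frac{\mathrm{wt}(m)-1}{20}\,\big[m\,dx\,dy\,dz/dg_0\big].$$
These eleven classes are independent. So $a\mapsto\eta_a$ has generic rank $11$, and in particular $\eta_a\neq0$ for general $a$.

For any monomial $m$, the periods of $\omega_m$ over $T$ are $O(t^{\mathrm{wt}(m)-1})$. Its periods over $V'$ converge to those on $X_b$. Therefore $t\omega_1\to\eta_a$, while for $m\ne1$ the class of $\omega_m$ tends to the corresponding class in $V'_{\mathbb C}$.

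These $p$ limits are independent, so they span $F^2$ at $t=0$. The variation along $t=0$ is thus the direct sum of a fixed Hodge structure on $V'$ and the K3-type variation $\mathbb C\eta_a$ on $T$. The period map of the latter is generically submersive onto its ten-dimensional domain.

**Step 4: the arcs.** The relevant component of that domain is a tube domain $M_{\mathbb R}+iC$, where $C$ is a component of the set of vectors of positive square. For a rational $v\in C$, the operator $\exp(sN_v)$ acts on it by $\xi\mapsto\xi+sv$.

Choose a torsion-free arithmetic group $\Gamma_T\subset O(T)$ that preserves this component and acts trivially on $A_T$. Its elements extend, by the identity on $V'$, to elements of $\Gamma_0$.

By Borel's theorem [Bo], a finite cover of an open subset of $\mathbb C^{11}$ maps algebraically to $\Gamma_T\backslash(M_{\mathbb R}+iC)$. This map is dominant by Step 3. By the same theorem, $s\mapsto\xi+sv$, for $\operatorname{Im}s>0$, defines a meromorphic arc in this quotient. For general $\xi$, the arc lifts after a ramified base change.

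Adjusting the marking by $\Gamma_T$, we obtain an arc in $\{t=0\}$ with $N\in\mathbb Q_{>0}N_v$. Its limit has $\mathrm{gr}_2=M_{\mathbb Q}\oplus V'$, with $M$ of type $(1,1)$. By Step 2, the Hodge classes are exactly $M_{\mathbb Q}$. Finally, move the arc off $\{t=0\}$ without changing its limit. ∎

**Proof of Theorem 3.** Suppose the period map extends to $S\to\Gamma\backslash D_\Sigma$. Let $\Sigma_0$ be the set of cones of the orbits that represent points of the image. The images of the $X_\sigma$ are open and $S$ is compact, so $\Sigma_0$ consists of finitely many $\Gamma$-orbits.

Choose a connected locally closed subvariety of $S^*$ that is finite étale over a dense Zariski open set $\mathcal H'\subset\mathcal H_d$, and take the base point in it. Any marked arc can be moved into $\mathcal H'$. Its marking can be realized by a path in $\mathcal H'$, since $\pi_1(\mathcal H')\to\pi_1(\mathcal H_d)$ is onto.

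Lift this path to $S^*$, and then lift the arc after a ramified base change. The lifted arc extends to $S$. By (K1) and the description of the period map, **every** marked arc therefore has $N\in\sigma^\circ$ for some $\sigma\in\Sigma_0$ such that $(\sigma,F)$ generates a nilpotent orbit.

Apply this to an arc from Proposition 7.1, with $N\in\mathbb Q_{>0}N_x$. The monodromy weight filtration is constant on $\sigma^\circ$, so it equals $\mathbb Re\subset e^\perp\subset V_{\mathbb R}$. Every element of $\sigma$ lowers it by two, and hence has the form $N_y$ with $y\in L_{\mathbb R}$.

By transversality, $y$ has type $(1,1)$. Since $\sigma$ is rational, it follows that $\sigma\subset M_{\mathbb R}$. Constancy of the weight filtration gives $y^2\ne0$ on $\sigma^\circ$, so $\sigma$ is positive.

We may change the marking of the arc by any element of $\Gamma_0$. By Lemma 6.1, this reaches every good copy of $M$, and both components of its set of vectors of positive square. So $(\dagger)$ holds, contradicting Proposition 6.3. ∎
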